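\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\underline{\delta}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Sharp laws for cusp excursions of random Weil--Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how close a random geodesic comes to a cusp by time $T$, for Weil--Petersson type metrics on surfaces. We prove a limit law, an integral test, and a law of the iterated logarithm with its exact constant. This closes the gap between the bounds of Gadre and Matheus.

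We prove the same laws for the Weil--Petersson metric on every moduli space of Riemann surfaces, with no assumption on the rate of mixing. In particular, the smallest systole met by a random geodesic up to time $T$ is $T^{-2/3+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

A Weil--Petersson type metric on a punctured surface is an incomplete, negatively curved metric whose cusps resemble the surface of revolution of $y=x^r$, with $r>2$. The Weil--Petersson metric on the modular surface has such a cusp, with $r=3$. Almost every geodesic avoids the cusp, but comes arbitrarily close to it.

Gadre--Matheus \cite{GM} showed that, for all large $T$, the closest approach by time $T$ lies between $T^{-(1+\eps)/r}$ and $T^{-(1-\eps)/2r}$. They used the exponential mixing proved by Burns--Masur--Matheus--Wilkinson \cite{BMMW2}. Their theorem is a relative of the logarithm laws of Sullivan \cite{Su}, Masur \cite{Ma2} and Kleinbock--Margulis \cite{KM}. Other relatives include the logarithm laws of Galatolo--Nisoli \cite{GN}, the limit laws for hyperbolic cusps in \cite{JKS,DFL}, and the dynamical versions \cite{HKKP} of the Robbins--Siegmund theorem \cite{RS} on minima of independent variables. All of these concern rapidly mixing systems.

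On the moduli spaces $\mathcal M_{g,n}$ with $3g-3+n>1$, the Weil--Petersson flow is mixing \cite{BMW}, but at best polynomially so \cite{BMMW1}, and to our knowledge no rate has been proved. For the distance to the boundary, which scales as the square root of the systole, \cite{GM} gives a lower bound with exponent $1/3$. Its upper bound has exponent at most $1/8$ and assumes polynomial mixing.

In this article we obtain the optimal form of both bounds, in both settings, unconditionally.

\subsection{Weil--Petersson type metrics}
We use the hypotheses of \cite{BMMW2,GM}. Let $S$ be a closed oriented surface with points $p_1,\dots,p_k$ removed. It carries a $C^5$ negatively curved metric whose completion is the closed surface and whose lift to the universal cover is geodesically convex. If $\delta_j$ is the distance to $p_j$, then for some $r_j>2$ the curvature satisfies
\begin{equation}\label{e.K}
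K=\sum_j\Big(-\frac{r_j(r_j-1)}{\delta_j^2}+O(\delta_j^{-1})\Big),\qquad
\|\nabla^mK\|=\sum_jO(\delta_j^{-2-m})\quad(m=1,2,3).
\end{equation}
Fix a cusp and write $M=S$, $d=\dim M$, $\delta=\delta_j$ and $r=r_j$. Let $\phi_t$ be the geodesic flow and $\mu$ the Liouville probability measure on $T^1M$. Put
\[
\Delta_T(v)=\inf_{0\le t\le T}\delta(\phi_tv)
\]
and
\begin{equation}\label{e.kappa}
\kappa=c_d\lim_{\eps\to0}\frac{\operatorname{vol}_{d-1}\{\delta=\eps\}}{\eps^r\operatorname{vol}(M)},\qquad
c_d=\frac{\operatorname{vol}(B^{d-1})}{\operatorname{vol}(S^{d-1})},
\end{equation}
where $B^{d-1}$ and $S^{d-1}$ are the Euclidean unit ball and sphere. We will see that the limit exists in $(0,\infty)$. Our main theorem is the following.

\begin{theorem}\label{t.main}
For every cusp of a Weil--Petersson type metric, the following hold.
\begin{enumerate}
\item For $\mu$-almost every $v$,
\[
\limsup_{T\to\infty}\frac{\kappa\,T\,\Delta_T(v)^r}{\log\log T}=1 .
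\]
\item Let $\psi>0$ be non-increasing and tend to $0$. The set of $v$ such that $\Delta_T(v)\le\psi(T)$ for arbitrarily large $T$ has measure $0$ if $\int^\infty\psi^r\,dt<\infty$, and measure $1$ otherwise.
\item For every $s>0$, $\ \mu\{\kappa\,T\,\Delta_T^r>s\}\to e^{-s}$ as $T\to\infty$.
\end{enumerate}
\end{theorem}

Thus the true exponent is $1/r$. For every $\eps>0$, almost every $v$ and all large $T$,
\[
\Big(\frac1{T(\log T)^{1+\eps}}\Big)^{1/r}\le\Delta_T(v)\le\Big(\frac{(1+\eps)\log\log T}{\kappa T}\Big)^{1/r},
\]
and each inequality fails for arbitrarily large $T$ if $\eps$ is replaced by $-\eps$. We do not study lower order corrections to (1).

\subsection{Moduli spaces}
Let $3g-3+n\ge1$. Normalise the Weil--Petersson metric as in \cite{W2}, so that $\|\nabla\ell_\alpha\|^2\sim2\ell_\alpha/\pi$ as the hyperbolic length $\ell_\alpha$ tends to $0$. Let $\sys$ denote the length of the shortest closed hyperbolic geodesic.

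\begin{theorem}\label{t.moduli}
The conclusions of Theorem \ref{t.main} hold for the Weil--Petersson flow on $\mathcal M_{g,n}$, with $\delta=\sqrt{2\pi\sys}$, $r=3$ and $d=6g-6+2n$. In particular, for almost every $v$,
\[
\min_{0\le t\le T}\sys(\phi_tv)=T^{-2/3+o(1)} .
\]
\end{theorem}

Here $\kappa=c_dA_{g,n}/\pi^2$, where $\mu\{\sys\le\ell\}\sim A_{g,n}\ell^2$. For example, $\kappa=3/\pi^5$ on $\mathcal M_{1,1}$. The statement is unchanged by passing to a finite cover, so in this setting $M$ denotes the finite manifold cover of $\mathcal M_{g,n}$ used in \cite{BMW}.

\subsection{Mixing and absolute continuity}
The dynamical input is qualitative. It is proved in \cite{BMMW2} for surfaces, and in \cite{BMW}, by means of \cite{KS}, for moduli spaces.

\begin{theorem}[Burns--Masur--Wilkinson; Burns--Masur--Matheus--Wilkinson]\label{t.pesin}
In both settings the flow is almost everywhere defined for all time, and is mixing. Almost every vector has local stable and unstable manifolds of dimension $d-1$, whose tangent spaces span a complement to the flow direction. Orbits on one such manifold approach each other exponentially fast, in forward and backward time respectively. These two families, and their saturations by the flow, are absolutely continuous.
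\end{theorem}

The difficulty is that deep excursions concentrate near the null set of geodesics that hit the cusp, about which Theorem \ref{t.pesin} says nothing. We overcome it by showing that the logarithmic derivative of Liouville measure along wavefronts is locally dominated by an integrable function, uniformly in the age of the wavefront. An integration by parts then bounds from below the conditional probability of a deep excursion given the past, and Birkhoff's theorem takes the place of a mixing rate.

Integration by parts along unstable directions is familiar from linear response theory \cite{Ru}. We also use Glaeser's square root bound for the derivative of a non-negative function, which was applied to curvature by Gerber--Wilkinson \cite{GW}.

\subsection{Organisation of the paper}
Section \ref{s.ibp} proves the integration by parts estimate. Section \ref{s.cusp} constructs a Clairaut function that measures the depth of an excursion. Section \ref{s.exc} proves Theorem \ref{t.main}. These sections are written for any dimension, and Section \ref{s.moduli} verifies their geometric hypotheses for moduli spaces.

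\section{Integration by parts along wavefronts}\label{s.ibp}

Let $M$ be a negatively curved manifold of finite volume with geodesically convex universal cover $\widetilde M$. Let $\ud>0$ be a bounded Lipschitz function whose superlevel sets $\{\ud\ge\eps\}$ are compact. We make two assumptions, for some $\lambda\ge1$. First, for all unit vectors $e,v,y$, writing $k=-\langle R(e,v)v,e\rangle\ge0$,
\begin{equation}\label{e.curv}
\|R\|\le C\ud^{-2},\qquad \|R(e,v)\|\le C\ud^{-1}\sqrt{k+1},\qquad
|\langle(\nabla_yR)(e,v)v,e\rangle|\le C\ud^{-\lambda}(k+\sqrt k).
\end{equation}
Second,
\begin{equation}\label{e.X}
\int X^{2\lambda}\,d\mu<\infty,\qquad\text{where } X(v)=1+\sup_{|t|\le2}\ud(\phi_tv)^{-1}.
\end{equation}

We identify tangent vectors to $T^1M$ with initial data $(Y,Y')$ of Jacobi fields. For an integer $T\ge2$, let $\mathcal D_T$ be the open set of $v$ whose geodesic $\gamma$ is defined on $[-T,0]$. Let $U_T(v)$ be the shape operator, at $\gamma(0)$, of the sphere in $\widetilde M$ centred at $\gamma(-T)$.

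Fix a relatively compact ball $\cB\subset M$ that lifts to $\widetilde M$. By Riccati comparison, $0\le U_T\le C_\cB$ over $\cB$, uniformly in $T$. Let $z(v,U)\in v^\perp$ be a $C^1$ function of $v$ and of a symmetric operator $0\le U\le C_\cB$ on $v^\perp$. Suppose it vanishes for $v$ outside a compact set $\mathcal K\subset T^1\cB$. Define a vector field on $\mathcal D_T$ by
\[
Z_T=\big(z(v,U_T),\,U_Tz(v,U_T)\big),
\]
and write $I_j=[-j-1,-j]$.

\begin{theorem}\label{t.ibp}
There is $\Lambda\in L^1(\mathcal K,\mu)$, independent of $T$, such that
\begin{equation}\label{e.ibp}
\Big|\int Z_Tf\,d\mu\Big|\le\int_{\mathcal K}|f|\,\Lambda\,d\mu
\end{equation}
whenever $f$ is bounded and locally Lipschitz near $\mathcal K\cap\mathcal D_T$ and $Z_Tf$ is integrable. Moreover, the Jacobi field $Y$ determined by $Z_T(v)$ satisfies
\begin{equation}\label{e.past}
\sum_{0\le j<T}X(\phi_{-j}v)\sup_{I_j}|Y|\le\Lambda(v).
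\end{equation}
\end{theorem}

\subsection{Contraction}
Fix $v\in T^1\cB\cap\mathcal D_T$. Along $\gamma$ put $Q=-R(\cdot,\dot\gamma)\dot\gamma\ge0$, $q(e)=\langle Qe,e\rangle$, and
\[
\|Y\|_*^2=|Y|^2+|Y'|^2+q(Y),\qquad X_j=X(\phi_{-j}v).
\]

\begin{lemma}\label{l.contract}
There is $\vartheta\in(0,1)$ such that the weights $w_j=\vartheta^{\#\{0\le i<j\,:\,\gamma(-i)\in\cB\}}$ have the following properties. If $Y$ is a normal Jacobi field with $Y(-T)=0$ and $|Y(0)|\le1$, then
\[
\sup_{I_j}|Y|\le w_j,\qquad\int_{I_j}\|Y\|_*^2\,dt\le Cw_j^2\qquad(0\le j<T).
\]
Moreover, $\Lambda_0=\sum_{j\ge0}w_jX_j^{2\lambda}$ is integrable over $T^1\cB$.
\end{lemma}

\begin{proof}
The function $|Y|$ is convex and increasing. Near $\cB$ the curvature is at most $-c<0$, so $|Y|''\ge c|Y|$ there. Hence $|Y(-i-1)|\le\vartheta|Y(-i)|$ whenever $\gamma(-i)\in\cB$, which gives the first bound.

Since $\langle Y,Y'\rangle'=|Y'|^2+q(Y)$, the integral of $|Y'|^2+q(Y)$ over $I_j$ is at most $\langle Y,Y'\rangle(-j)$. This is at most $C_\cB$ if $j=0$. If $j\ge1$, convexity bounds it by $|Y(-j)||Y(1-j)|\le w_j^2/\vartheta$.

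Finally, by invariance of $\mu$,
\[
\int_{T^1\cB}\Lambda_0\,d\mu=\int X(u)^{2\lambda}\sum_{j\ge0:\ \phi_ju\in T^1\cB}\vartheta^{\#\{1\le i\le j\,:\,\phi_iu\in T^1\cB\}}\,d\mu(u)\le\frac1{1-\vartheta}\int X^{2\lambda}d\mu,
\]
because the exponents in the sum are distinct.
\end{proof}

\subsection{Two identities for the Green function}
Let $A$ be the Jacobi tensor on $\dot\gamma^\perp$ with $A(-T)=0$ and $A'(-T)=I$. Then $U=A'A^{-1}$ is positive, $U'+U^2=Q$ and $U(0)=U_T(v)$. For $-T<t\le0$ put
\[
G(t)=A(t)\Big(\int_t^0A^{-1}(A^{-1})^*\,du\Big)A(t)^*,\qquad\theta=\tr(GQG)+\tr(GU^2G).
\]

\begin{lemma}\label{l.green}
For $0\le j<T$,
\[
\int_{I_j}\tr(GQ)\,dt\le CX_j,\qquad\int_{-j-1}^0\theta\,dt\le2d(j+1).
\]
\end{lemma}

\begin{proof}
We have $G'=UG+GU-I$ and $G(0)=0$. It follows that $\bar U=G^{-1}-U$ solves the time-reversed Riccati equation $\bar U'=\bar U^2-Q$. It is positive near $0$, hence on $(-T,0)$. Therefore $0\le\tr(GU)\le d$. Also, $U-UGU=\bar U-\bar UG\bar U$ is bounded above by both $U$ and $\bar U$. Differentiating gives
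\begin{align*}
(\tr GU)'&=\tr(GQ)-\tr(U-UGU),\\
(\tr GUG)'&=\theta+2\tr(UGUG)-2\tr(GU)\ \ge\ \theta-2d .
\end{align*}
For $t\in I_j$, one of $[t-1,t]$ and $[t,t+1]$ lies in $[-T,0]$, and on it $\|Q\|\le CX_j^2$. By Riccati comparison, one of $U(t)$ and $\bar U(t)$ is at most $CX_j$. Integrating the first identity gives the first bound. Integrating the second gives the other, since $\tr GUG$ is non-negative and vanishes at $0$.
\end{proof}

\subsection{Distortion}
Let $\cJ_T(v)=\det A(0)$. Consider a variation $\gamma_s$ of $\gamma$ by unit speed geodesics with $\gamma_s(-T)$ fixed, whose Jacobi field $Y$ has $|Y(0)|\le1$.

\begin{lemma}\label{l.dist}
We have $|\partial_s\log\cJ_T|+\|\nabla_sU_T\|\le C\Lambda_0(v)$.
\end{lemma}

\begin{proof}
We use the induced connection on the bundle $\dot\gamma_s^\perp$. Since $\nabla_t\dot\gamma_s=0$, its curvature $\mathsf R=[\nabla_t,\nabla_s]$ is the compression of $R(\dot\gamma,Y)$ to $\dot\gamma^\perp$. Differentiating the Riccati equation shows that $W=\nabla_sU$ satisfies
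\[
W'+UW+WU=B,\qquad B=\nabla_sQ+[\mathsf R,U].
\]
Thus $(A^*WA)'=A^*BA$. Also $W$ is bounded near $-T$, because the singular part $I/(t+T)$ of $U$ does not depend on $s$. Consequently
\begin{equation}\label{e.var}
\partial_s\log\cJ_T=\int_{-T}^0\tr W\,dt=\int_{-T}^0\tr(BG)\,dt,\qquad
\langle W(0)y(0),y(0)\rangle=\int_{-T}^0\langle By,y\rangle\,dt,
\end{equation}
for every normal Jacobi field $y$ vanishing at $-T$.

For $e\perp\dot\gamma$ we have
\[
\langle Be,e\rangle=-\langle(\nabla_YR)(e,\dot\gamma)\dot\gamma,e\rangle-2\langle R(e,Y')\dot\gamma,e\rangle-2\langle\mathsf Re,Ue\rangle .
\]
Apply Cauchy--Schwarz, for the non-negative form $w\mapsto-\langle R(e,w)w,e\rangle$, to the middle term. Then \eqref{e.curv} gives, on $I_j$,
\begin{equation}\label{e.B}
|\langle Be,e\rangle|\le CX_j^\lambda\Big(|Y|\,q(e)+\|Y\|_*\,|e|\,\big(\sqrt{q(e)}+|Ue|\big)\Big).
\end{equation}
Take $e=y$, so that $Ue=y'$. Lemma \ref{l.contract} and \eqref{e.var} give $\|W(0)\|\le C\sum w_j^3X_j^\lambda\le C\Lambda_0$.

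Next, sum \eqref{e.B} over an orthonormal eigenbasis of $G$, weighted by the eigenvalues. This gives
\[
|\tr(BG)|\le CX_j^\lambda\big(|Y|\tr(GQ)+\|Y\|_*\sqrt\theta\,\big).
\]
With $\theta_j=\int_{I_j}\theta\,dt$, Lemmas \ref{l.contract} and \ref{l.green} yield
\[
\int_{I_j}|\tr(BG)|\,dt\le Cw_jX_j^\lambda\big(X_j+\sqrt{\theta_j}\big)\le Cw_j\big(X_j^{2\lambda}+\theta_j\big).
\]
The $w_j$ are non-increasing and $\theta_0+\dots+\theta_j\le2d(j+1)$. Summation by parts gives $\sum w_j\theta_j\le2d\sum w_j\le2d\Lambda_0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ibp}]
Take $\Lambda=C\Lambda_0$. Then \eqref{e.past} follows from Lemma \ref{l.contract}.

Fix a lift of $\cB$. Parametrise $v$ by $o=\gamma(-T)\in\widetilde M$ and by the point $\gamma(0)$ of the sphere $S(o,T)$. By invariance, $\mu$ is a constant multiple of $\cJ_T^{-1}\,d\mathrm{vol}_{S(o,T)}\,d\mathrm{vol}(o)$. By geodesic convexity, $S(o,T)$ is a closed hypersurface of $\widetilde M$ without boundary. On it, $Z_T$ becomes the compactly supported $C^1$ vector field $z$. The divergence theorem gives
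\[
\int_{S(o,T)}(zf)\,\cJ_T^{-1}=-\int_{S(o,T)}f\,\big(\operatorname{div}z-z\log\cJ_T\big)\,\cJ_T^{-1}.
\]
By the chain rule and Lemma \ref{l.dist}, the bracket is $O(\Lambda_0)$. Integrating over $o$ proves \eqref{e.ibp}.
\end{proof}

\section{Cusp geometry}\label{s.cusp}

\subsection{Local structure near a cusp}\label{ss.local}
We use an auxiliary Lipschitz function $\delta^{(2)}$. On a surface $\delta^{(2)}\equiv1$; on moduli space it will measure the second shortest curve. For small $\sigma>0$ put $\cN_\sigma=\{\delta<\sigma<\delta^{(2)}\}$. Let $J$ be the complex structure, which is parallel. On $\cN_\sigma$, let $V=\nabla\delta/|\nabla\delta|$ and let $\Pi$ be the orthogonal projection onto the span of $V$ and $JV$. We need the following facts.
\begin{enumerate}
\item[(C1)] The limit \eqref{e.kappa} exists in $(0,\infty)$, and $\mu\{\delta\le\eps\}=O(\eps^{r+1})$. The proportion of $\{\delta=\eps\}$ on which $\delta^{(2)}<3\sigma$ tends to $0$ with $\sigma$, uniformly in $\eps<\sigma$.
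\item[(C2)] On $\cN_\sigma$, for unit vectors $w,y$ and with constants depending on $\sigma$,
\begin{gather*}
|\nabla\delta|=1+O(\delta),\qquad\nabla_wV=\frac r\delta\langle w,JV\rangle JV+O(1),\\
-R(y,w)w=\frac{r(r-1)}{\delta^2}\langle y,J\Pi w\rangle J\Pi w+O(\delta^{-1}).
\end{gather*}
\end{enumerate}
On a surface $\Pi=I$, and (C2) is \eqref{e.K} together with \cite[Proposition 2.1]{BMMW2}, which also shows that $\delta$ is $C^4$ near the cusp. The length of $\{\delta=\eps\}$ then has logarithmic derivative $r/\eps+O(1)$, which gives (C1).

By Santal\'o's formula, the inward flux of $\mu$ through $\{\delta=\eps\}$ is $(\kappa+o(1))\eps^r$. Hence, as $\eps\to0$ and uniformly in $T$,
\begin{equation}\label{e.flux}
\mu\{\Delta_T\le\eps\}\le(\kappa+o(1))\,T\eps^r+O(\eps^{r+1}).
\end{equation}
Section \ref{s.ibp} applies to surfaces with $\ud=\min_j\delta_j$ and $\lambda=1$. Indeed, $|K|\asymp\ud^{-2}$ and $|\nabla K|\le C|K|/\ud$ give \eqref{e.curv}. Applying \eqref{e.flux} to each cusp gives \eqref{e.X}, since every $r_j>2$.

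\subsection{A Clairaut function}
Put $a=\langle v,V\rangle$, $b=\langle v,JV\rangle$ and $\rho=\sqrt{a^2+b^2}$. Along geodesics in $\cN_\sigma$, (C2) gives
\begin{equation}\label{e.ode}
\delta'=(1+O(\delta))\,a,\quad a'=\frac{rb^2}\delta+O(1),\quad b'=-\frac{rab}\delta+O(1),\quad\rho'=O(1),\quad\Pi'=O(1).
\end{equation}
Call $v_0$ a \emph{direct hit} at time $t_0$ if, on $[0,t_0)$, its geodesic satisfies $\delta\le\sigma/2$, $\delta^{(2)}\ge2\sigma$ and $a\le-\sigma$, and if $\delta\to0$ as $t\to t_0$. For $v$ near $v_0$, let $t(v)$ be the first time at which $a=0$ or $\delta$ reaches $0$. Let $\delta_*(v)\ge0$ be the value of $\delta$ at that time.

\begin{proposition}\label{p.clairaut}
Let $v_0\in T^1\cB$ be a direct hit at time $t_0<\tau$, and let $\eta>0$. There are a neighbourhood $O\subset T^1\cB$ of $v_0$, a Lipschitz function $F$ on $O$ and a $C^1$ function $z_0(v,U)\in v^\perp$ such that, on $O$,
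\[
t(v)<\tau,\qquad\delta_*^r\le|F|\le(1+\eta)\delta_*^r .
\]
Moreover, off the null set $\{F=0\}$, we have $|dF(z_0,Uz_0)-1|\le\eta$ for all $0\le U\le C_\cB$.
\end{proposition}

\begin{proof}
\emph{The turning point.} Take $t_1<t_0$ close to $t_0$, and then $v$ close to $v_0$. Then $a<0$ on $[0,t_1]$, and $\delta=O(t_0-t_1)$ at time $t_1$. For a fixed time afterwards the geodesic, as long as it exists, stays in $\cN_\sigma$ and has $\rho\ge\sigma/2$. During that time, and before $t(v)$,
\[
(\delta a)'=a^2+rb^2+O(\delta)\ge\sigma^2/8 .
\]
So $t(v)-t_1=O(t_0-t_1)$. Letting $t_1\to t_0$, we find that, as $v\to v_0$, we have $t(v)\to t_0$ and $\delta_*(v)\to0$, and $\rho$ at time $t(v)$ tends to some $\rho_0\ge\sigma$.

Let $L=\delta^rb$, so that $L'=O(\delta^r)$ by \eqref{e.ode}. Put $F_0(v)=L(\phi_{t(v)}v)$ if $\delta_*(v)>0$, and $F_0(v)=0$ otherwise. Then $|F_0|=(\rho_0+o(1))\delta_*^r$ as $v\to v_0$. Where $\delta_*>0$ we have $a'\asymp1/\delta$ at time $t(v)$, so $t(v)$ and $F_0$ are $C^1$ there. Since $\delta$ decreases until $t(v)$, the functions $\delta_*$ and $F_0$ are also continuous at their zeros. These zeros form a null set by \eqref{e.flux}.

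\emph{Jacobi fields.} For any Jacobi field $Y$ put $\cE=|Y'|+r\rho|Y|/\delta$. On $[0,t(v))$ we have $|Y''|\le(r(r-1)\rho^2/\delta^2+C/\delta)|Y|$ and $|\delta'|\le\rho+C\delta$. Hence $\cE'\le(r\rho/\delta+C)\cE$. Since $a<0$, we have $\rho+a\le Cb^2$, and so
\[
(\log\delta^r\cE)'\le r(\rho+a)/\delta+C\le Cb^2/\delta+C .
\]
The right side has bounded integral, by the equation for $a'$. Therefore
\begin{equation}\label{e.growth}
(\delta^r\cE)(t')\le C\,(\delta^r\cE)(t)\qquad(0\le t\le t'<t(v)).
\end{equation}

\emph{The derivative of $F_0$.} Put $N=\delta^rJV$ and $N_1=r\delta^{r-1}J\Pi\dot\gamma$. By (C2) and \eqref{e.ode},
\[
\nabla_wN=r\delta^{r-1}J\Pi w+O(\delta^r|w|),
\]
and both $N_1'$ and $QN$ equal $r(r-1)\delta^{r-2}aJ\Pi\dot\gamma+O(\delta^{r-1})$. Thus the functional
\[
\beta_{v,t}(Y)=\langle N,Y'\rangle(t)-\langle N_1,Y\rangle(t)
\]
has $t$-derivative $O(\delta^r\cE)$. This is $O(\cE(0))$ by \eqref{e.growth}. In particular, $\beta=\lim_{t\to t_0}\beta_{v_0,t}$ exists.

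Since $L=\langle N,\dot\gamma\rangle$ and $J\Pi$ is skew, $dL(Y(t),Y'(t))=\beta_{v,t}(Y)+O(\delta^{r+1}\cE)$. Also $da(Y,Y')=O(\cE)$. So if $\delta_*(v)>0$, the derivative of $t(v)$ in the direction $Y$ is $O(\delta\cE)$, evaluated at time $t(v)$. Combining these estimates, for $t<t(v)$,
\[
dF_0(Y)=\beta_{v,t}(Y)+O\big(t(v)-t+\delta_*(v)\big)\,\cE(0).
\]
Let $v\to v_0$ and then $t\to t_0$. This shows that $dF_0\to\beta$ as $v\to v_0$ through $\{F_0\ne0\}$. As $F_0$ is continuous and has bounded derivative off its zero set, it is Lipschitz near $v_0$.

\emph{Transversality.} The Wronskian is non-degenerate, so $\beta(Y)=\langle P,Y'\rangle-\langle P',Y\rangle$ for a Jacobi field $P$ along the geodesic of $v_0$. By \eqref{e.growth}, $|\beta(Y)-\beta_{v_0,t}(Y)|\le C(t_0-t)(\delta^r\cE)(t)$ for every $Y$. Hence
\[
P=N+O((t_0-t)\delta^r),\qquad P'=N_1+O((t_0-t)\delta^{r-1}).
\]
So $P\not\equiv0$, while $P$ and $P'$ tend to $0$ as $t\to t_0$. The affine function $\langle P,\dot\gamma\rangle$ therefore vanishes, and the convex function $|P|^2$ has negative derivative at $0$. For $y=P(0)$ and every $U\ge0$,
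\[
\beta(y,Uy)=\langle y,Uy\rangle-\langle P'(0),P(0)\rangle>0 .
\]
Extend $y$ to a $C^1$ section of $v^\perp$, and $\beta$ to a $C^1$ one-form, near $v_0$. Put $c=(1+\eta/2)/\rho_0$. Then $F=cF_0$ and $z_0=y/(c\,\beta(y,Uy))$ have the required properties on a small enough $O$.
\end{proof}

\section{Excursions}\label{s.exc}

\subsection{Smoothed records of the depth}
Fix a small $\eta>0$ and a time step $\tau$ with $1/\tau\in\mathbb N$. Let $(\xi_j)_{j\in\mathbb Z}$ be independent random variables, independent of $v$, with a common smooth density $p$ supported in $[0,\eta]$. Write $\PP$ for the joint law of $(v,\xi)$, where $v$ has law $\mu$. Put
\[
m_j=\Delta_\tau(\phi_{j\tau}v),\qquad\widehat m_j=e^{\xi_j}m_j,\qquad\cF_j=\sigma(\widehat m_i:i<j).
\]
Thus $m_j\le\widehat m_j\le e^\eta m_j$. The noise lets us differentiate functions of the past with respect to $v$. Let $\Theta$ be the product of $\phi_\tau$ and the shift on $\xi$. It is mixing, hence ergodic, and $\widehat m_j=\widehat m_0\circ\Theta^j$.

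\subsection{The conditional probability of a deep excursion}

\begin{proposition}\label{p.lower}
Let $\kappa'<\kappa$. For suitable $\eta$, $\tau$ and $\eps_0>0$, there is a bounded $\cF_0$-measurable function $H\ge0$ with $\EE H>\kappa'\tau$ such that
\[
\PP(\widehat m_0\le\eps\mid\cF_0)\ge H\eps^r\qquad(0<\eps\le\eps_0).
\]
\end{proposition}

\begin{proof}
\emph{Initial positions.} Consider the unit vectors $w$ with $\delta=\eps$, $\delta^{(2)}\ge3\sigma$ and $a\le-2\sigma$. By (C1), we can fix $\sigma$ so that they carry flux at least $(1-\eta)\kappa\eps^r$ for all small $\eps$. Since $a'\ge-C$, we can then fix $\tau$ so that $\phi_{-t}w$ satisfies $\delta\le\sigma/2$, $\delta^{(2)}\ge2\sigma$ and $a\le-\sigma$ for $0\le t\le\tau$.

Let $\mathcal A_\eps$ be the set of these vectors $\phi_{-t}w$ with $\eta\tau\le t\le(1-\eta)\tau$. The parametrisation by $(w,t)$ is injective, since $\delta$ is monotone along these segments. So
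\[
\mu(\mathcal A_\eps)\ge(1-3\eta)\kappa\tau\eps^r .
\]
We have $ct\le\delta(\phi_{-t}w)\le\eps+Ct$. Hence the $\mathcal A_\eps$ lie in a fixed compact set, and their accumulation points as $\eps\to0$ form a compact set $\Sigma$ of direct hits at times less than $\tau$.

Cover $\Sigma$ by finitely many neighbourhoods $O_i$ from Proposition \ref{p.clairaut}, with functions $F_i$. Choose $C^1$ functions $\chi_i\ge0$, compactly supported in $O_i$, with $\sum\chi_i\le1$ and with equality near $\Sigma$. For small $\eps$ we have $\sum\chi_i=1$ on $\mathcal A_\eps$, and $|F_i|\le(1+\eta)\eps^r$ on $\mathcal A_\eps\cap O_i$. Also $m_0^r\le|F_i|$ on $O_i$. Therefore, for all small $u_0$ and all $u>0$,
\begin{equation}\label{e.mass}
\sum_i\EE\big[\chi_iu_0^{-1}\one_{|F_i|\le u_0}\big]\ge(1-4\eta)\kappa\tau,\qquad
\sum_i\chi_i\one_{|F_i|\le u}\le\one_{m_0^r\le u}.
\end{equation}

\emph{A threshold chosen by the past.} Let $u$ be a Borel function of $(\log\widehat m_{-1},\dots,\log\widehat m_{-k})$ with finitely many values, all in $(0,u_0]$. Fix $i$ and drop it from the notation. Take an integer $T\ge\max(2,k\tau)$ and form $Z_T$ from $z=\chi z_0$. Then $|Z_TF-\chi|\le\eta\chi$ almost everywhere. With $\Psi(x)=\max(-1,\min(1,x))$, put
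\[
f(v)=\int_{\mathbb R^k}\Big[\Psi\Big(\frac{F(v)}{u(x)}\Big)-\Psi\Big(\frac{F(v)}{u_0}\Big)\Big]\prod_{j=1}^kp\big(x_j-\log m_{-j}(v)\big)\,dx .
\]
This function is locally Lipschitz on $O\cap\mathcal D_T$. The square bracket is bounded by $2$ and vanishes when $|F|\ge u_0$. By \eqref{e.past}, $\sum_{j\le k}|Z_T\log m_{-j}|\le C\Lambda$. Hence, almost everywhere,
\[
Z_Tf=(Z_TF)\;\EE\big[u^{-1}\one_{|F|\le u}-u_0^{-1}\one_{|F|\le u_0}\,\big|\,v\big]+O\big(\Lambda\one_{|F|\le u_0}\big),
\]
with a constant independent of $k$, $u$ and $u_0$. Theorem \ref{t.ibp} now gives
\[
(1+\eta)\,\EE\big[\chi u^{-1}\one_{|F|\le u}\big]\ge(1-\eta)\,\EE\big[\chi u_0^{-1}\one_{|F|\le u_0}\big]-C\int_{\operatorname{supp}\chi\,\cap\{|F|\le u_0\}}\Lambda\,d\mu .
\]
The last integral tends to $0$ with $u_0$, since $\Lambda$ is integrable and $\{F=0\}$ is null. Sum over $i$ and use \eqref{e.mass}. We can then fix $u_0$ so that, for every $k$ and $u$,
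\begin{equation}\label{e.adapt}
\EE\big[u^{-1}\one_{m_0^r\le u}\big]\ge(1-7\eta)\kappa\tau .
\end{equation}
By approximation, this holds for every $\cF_0$-measurable $u$ with finitely many values in $(0,u_0]$.

\emph{Conclusion.} Using a regular conditional distribution, put $h_x=x^{-1}\PP(m_0^r\le x\mid\cF_0)$. Apply \eqref{e.adapt} with $u$ a minimiser of $h_x$ over a finite subset of $(0,u_0]$ containing $u_0$, and let this subset increase to a dense set. Distribution functions are right continuous, so $h=\inf_{0<x\le u_0}h_x$ satisfies $\EE h\ge(1-7\eta)\kappa\tau$. Take $H=e^{-r\eta}h$ and $\eps_0=u_0^{1/r}$, with $\eta$ small enough.
\end{proof}

\subsection{Occurrence of deep excursions}
We now prove part (2) of Theorem \ref{t.main} and the upper bounds in parts (1) and (3). Fix $0<\kappa'<\kappa$, take $H$ from Proposition \ref{p.lower} and put $H_j=H\circ\Theta^j$. By Birkhoff's theorem, almost surely the event
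\[
\mathcal G_k=\Big\{\sum_{0\le j<k}H_j\ge\kappa'\tau k\Big\}
\]
holds for all large $k$.

\begin{proof}[Proof of (2)]
Suppose that $\int^\infty\psi^r<\infty$. By \eqref{e.flux} and the Borel--Cantelli lemma, almost surely $m_j>\psi(j\tau)$ for all large $j$. So $\delta(\phi_tv)>\psi(t)$ for large $t$. Since $\psi$ decreases to $0$, we get $\Delta_T>\psi(T)$ for large $T$.

Suppose that the integral diverges, and put $\psi_j=\psi((j+1)\tau)$. Summation by parts shows that $\sum H_j\psi_j^r=\infty$ almost surely. Hence $\sum\PP(\widehat m_j\le\psi_j\mid\cF_j)=\infty$. By L\'evy's conditional Borel--Cantelli lemma, $\Delta_{(j+1)\tau}\le\widehat m_j\le\psi_j$ infinitely often.
\end{proof}

\begin{proof}[Proof of the upper bounds in (1) and (3)]
For $\eps\le\eps_0$, the sequence $\prod_{0\le j<k}\big(e^{H_j\eps^r}\one_{\widehat m_j>\eps}\big)$ is a supermartingale, by Proposition \ref{p.lower}. Therefore
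\[
\PP\big(\{\Delta_{k\tau}>\eps\}\cap\mathcal G_k\big)\le e^{-\kappa'\tau k\eps^r}.
\]
Since $\PP(\mathcal G_k)\to1$ and $\kappa'$ is arbitrary, $\limsup_T\mu\{\kappa T\Delta_T^r>s\}\le e^{-s}$.

Next fix $c>1$, let $k_i=\lfloor c^i\rfloor$, and define $\eps_i$ by $\kappa'\tau k_i\eps_i^r=c\log i$. The bounds $i^{-c}$ are summable, so almost surely $\Delta_{k_i\tau}\le\eps_i$ for all large $i$. As $\Delta_T$ is monotone, $\limsup\kappa'T\Delta_T^r/\log\log T\le c^2$. Let $c\to1$ and $\kappa'\to\kappa$.
\end{proof}

\subsection{Long intervals without deep excursions}
For the rest of this section $\tau=1$, and $\eta>0$ is arbitrarily small. Fix $s\in(0,1)$. For $L\in\mathbb N$ define $\eps_L$ by $\kappa L\eps_L^r=s$, and put
\[
q_L=\PP(\Delta_L\le\eps_L\mid\cF_0).
\]

\begin{proposition}\label{p.upper}
Almost surely, $\limsup_{L\to\infty}q_L\le s$.
\end{proposition}

\begin{proof}
We show that
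\begin{equation}\label{e.nu}
\limsup_{L\to\infty}\nu\{\Delta_L\le\eps_L\}\le s
\end{equation}
for two classes of probability measures $\nu$, and then condition on the past.

\emph{Absolutely continuous measures.} Let $\nu\ll\mu$. We use Eagleson's averaging argument \cite{Ea}. By the ergodic theorem, $\nu_l=l^{-1}\int_0^l(\phi_t)_*\nu\,dt$ tends to $\mu$ in total variation. The set $E=\{\Delta_T\le\eps\}$ is contained in $\{\Delta_l\le\eps\}\cup\phi_{-t}E$ for $0\le t\le l$. So
\[
\nu(E)\le\nu\{\Delta_l\le\eps\}+\mu(E)+\|\nu_l-\mu\| .
\]
By \eqref{e.flux}, $\limsup\nu(E)\le s'$ whenever $\eps\to0$ and $\kappa T\eps^r\to s'$.

\emph{Measures on unstable manifolds.} By Theorem \ref{t.pesin}, there is a measurable partition $\zeta$ into subsets of local unstable manifolds, whose conditional measures $\mu^\zeta$ are absolutely continuous on the leaves. Take a typical atom and $\nu\ll\mu^\zeta$. Choose $w$ with law $\nu$, and then choose $w'$ by normalised volume in the local weak stable manifold of $w$. By absolute continuity of the weak stable family, the law of $w'$ is absolutely continuous with respect to $\mu$.

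Since $r>2$, part (2) gives $\delta(\phi_tw')\ge t^{-1/2}$ for large $t$. The two orbits converge exponentially after a time shift $c$, so $\delta(\phi_{t+c}w')/\delta(\phi_tw)\to1$. Fix $c_1>1$. Almost surely, for all large $L$, the inequality $\Delta_L(w)\le\eps_L$ then implies $\Delta_{c_1L}(w')\le c_1\eps_L$. The first case, with $c_1\to1$, gives \eqref{e.nu}.

\emph{Conditioning on the past.} Let $P_v$ be the law of $(\log\widehat m_j)_{j<0}$ given $v$. These are product measures, so
\[
\|P_v-P_w\|\le C\sum_{j<0}|\log m_j(v)-\log m_j(w)| .
\]
The sum is finite for typical $v,w$ in the same atom, by exponential convergence and part (2) in reversed time. Since $\ell^1$ is separable, the $P_v$, for typical $v$ in a given atom, form a separable set in total variation. They are therefore all absolutely continuous with respect to one probability measure.

By Bayes' formula, the conditional law of $v$ given $\zeta$ and $\cF_0$ is then absolutely continuous with respect to $\mu^\zeta$. So it satisfies \eqref{e.nu} almost surely. Taking conditional expectations given $\cF_0$ and applying Fatou's lemma finishes the proof.
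\end{proof}

\begin{proof}[Proof of the lower bound in (3)]
Let $E_i$ be the event that $\widehat m_j>\eps_L$ for $0\le j<iL$. By stationarity,
\[
\PP(E_{i+1})\ge(1-s)\PP(E_i)-\EE(q_L-s)^+ .
\]
The last term tends to $0$, so $\liminf_L\PP(E_n)\ge(1-s)^n$ for fixed $n$. On $E_n$ we have $\Delta_{nL}>e^{-\eta}\eps_L$. Given $x>0$ and large $n$, take $s=e^{2r\eta}x/n$ and $L=\lceil T/n\rceil$. This gives
\[
\liminf_{T\to\infty}\mu\{\kappa T\Delta_T^r>x\}\ge(1-e^{2r\eta}x/n)^n .
\]
Let $n\to\infty$ and $\eta\to0$.
\end{proof}

\begin{proof}[Proof of the lower bound in (1)]
Fix $s$ so small that $1-s>e^{-(1+\eta)s}$. By Proposition \ref{p.upper}, there are $L_0$ and a set $\Gamma\in\cF_0$ of positive probability on which $1-q_L\ge e^{-(1+\eta)s}$ for all $L\ge L_0$. Call a time $j$ \emph{good} if $\Theta^j(v,\xi)\in\Gamma$. This event belongs to $\cF_j$.

\emph{Choice of scales.} Let $\mathcal R$ be the return time to $\Gamma$. It is integrable over $\Gamma$ by Kac's lemma, so the numbers $a_k=2^k\PP(\Gamma\cap\{\mathcal R>\eta2^k\})$ are summable. For large $i$, let $k_i$ minimise $a_k$ over the integers in $[(2i)^{1+\eta},(2i+1)^{1+\eta}]$. Then
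\[
\sum_ii^\eta a_{k_i}<\infty,\qquad k_{i+1}-k_i\ge ci^\eta .
\]
Put $L_i=2^{k_i}$ and $n_i=\lfloor\log i/((1+\eta)s)\rfloor$. The probability that some good time in $[0,2n_iL_i]$ is followed by a gap longer than $\eta L_i$ is $O(n_ia_{k_i})$. This is summable, so almost surely there is no such gap for large $i$. Similarly, by \eqref{e.flux}, almost surely
\begin{equation}\label{e.start}
\Delta_{L_i/i^2}>\eps_{L_i}\quad\text{for all large }i.
\end{equation}

\emph{Trials.} Starting at the first good time $j\ge0$, run consecutive trials indexed by large $i$. Trial $i$ consists of $n_i$ consecutive steps. A step that starts at a good time $l$ ends at the first good time $l'\ge l+(1-\eta)L_i$. It \emph{succeeds} if $\widehat m_j>\eps_{L_i}$ for $l\le j<\min(l',l+L_i)$.

The times $l,l'$ are stopping times. Success is $\cF_{l'}$-measurable, and has probability at least $e^{-(1+\eta)s}$ given $\cF_l$. So, given the past, all steps of trial $i$ succeed with probability at least $1/i$. By L\'evy's lemma, almost surely this happens for infinitely many $i$.

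Let $t_i$ be the starting time of trial $i$. By Birkhoff's theorem, every interval $[t,2t]$ with $t$ large contains a good time. Hence $t_{i+1}\le4^{n_i}\max(t_i,L_i)$ for large $i$. Now $4^{n_i}=i^{O(1)}$, whereas $L_{i+1}/L_i\ge2^{ci^\eta}$. It follows that $t_i\le L_i/i^2$ for all large $i$.

\emph{Conclusion.} For large $i$ there are no long gaps, so each step of trial $i$ has length at most $L_i$. If all these steps succeed, then \eqref{e.start} gives $\Delta_{T_i}>e^{-\eta}\eps_{L_i}$ for $T_i=(1-\eta)n_iL_i$. Since $\log\log T_i\sim(1+\eta)\log i$, almost surely
\[
\limsup_{T\to\infty}\frac{\kappa T\Delta_T^r}{\log\log T}\ge e^{-r\eta}\frac{1-\eta}{(1+\eta)^2}.
\]
Letting $\eta\to0$ completes the proof of Theorem \ref{t.main}.
\end{proof}

\section{The Weil--Petersson metric on moduli spaces}\label{s.moduli}

The Weil--Petersson metric is K\"ahler, negatively curved and of finite volume. Teichm\"uller space $\mathcal T$ is geodesically convex; see \cite{W1}. We take $\ud=\delta=\sqrt{2\pi\sys}$. For a simple closed curve $\alpha$ put $\delta_\alpha=\sqrt{2\pi\ell_\alpha}$. Let $\delta^{(2)}$ be the minimum of $1$ and the second smallest $\delta_\alpha$, counted with multiplicity.

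To prove Theorem \ref{t.moduli}, it remains to verify (C1), (C2), \eqref{e.curv} and \eqref{e.X}. We do this with $r=3$ and $\lambda=4/3$.

\subsection{Wolpert's expansions}
Call $\alpha$ \emph{short} if $\ell_\alpha$ is below a small fixed constant. Define $V_\alpha$ and $\Pi_\alpha$ from $\delta_\alpha$ as in Section \ref{ss.local}, and put $\omega_\alpha(e,v)=\langle J\Pi_\alpha e,v\rangle$. Wolpert proved that, uniformly for short $\alpha$ and unit $w$,
\begin{equation}\label{e.W1}
|\nabla\delta_\alpha|=1+O(\delta_\alpha^6),\qquad
\nabla_wV_\alpha=\frac3{\delta_\alpha}\langle w,JV_\alpha\rangle JV_\alpha+O(\delta_\alpha^3);
\end{equation}
see \cite[Section 3]{W2}. The gradient bound there is uniform for curves of bounded length, so $\delta$ and $\delta^{(2)}$ are Lipschitz. Also $\nabla\omega_\alpha=O(1)$, because the main term in \eqref{e.W1} only rotates the plane spanned by $V_\alpha$ and $JV_\alpha$.

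We also use his curvature estimates \cite{W3}, in the form collected in \cite[Section 4]{BMW}. The vectors $V_\alpha,JV_\alpha$, for short $\alpha$, extend to a frame whose Gram matrix and its inverse are uniformly bounded. Each of them has inner product $O(\delta_\alpha^3)$ with the other frame vectors. The plane spanned by $V_\alpha,JV_\alpha$ has curvature $-3/(\pi\ell_\alpha)+O(\ell_\alpha)$. All other components of $R$ in this frame are $O(1)$. In tensor form, for unit vectors,
\begin{equation}\label{e.W2}
-\langle R(e,v)v',e'\rangle=\sum_{\alpha\text{ short}}\frac6{\delta_\alpha^2}\,\omega_\alpha(e,v)\,\omega_\alpha(e',v')+O(1).
\end{equation}
Formulas \eqref{e.W1} and \eqref{e.W2} give (C2) and the first two bounds in \eqref{e.curv}.

\subsection{Volumes}
In Fenchel--Nielsen coordinates, the volume form is a constant multiple of $\prod d\ell_i\,d\tau_i$. On $\mathcal T/\operatorname{Stab}(\alpha)$, the function $\ell_\alpha$ therefore has density proportional to $\ell\,\mathcal V_\alpha(\ell)$. Here $\mathcal V_\alpha(\ell)$ is the volume of the moduli space of the surface cut along $\alpha$. It is a polynomial with $\mathcal V_\alpha(0)>0$, by Mirzakhani \cite{Mi}.

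Extending the short curves to a pants decomposition of bounded length shows that the locus where a second curve has length at most $\ell'$ contributes $O(\ell\,\ell'^2)$ to this density. There are finitely many orbits of curves $\alpha$. So the coarea formula and \eqref{e.W1} give (C1), with $\kappa=c_dA_{g,n}/\pi^2$. Then \eqref{e.flux} gives $\mu\{X>x\}=O(x^{-3})$. Since $2\lambda<3$, this proves \eqref{e.X}.

\subsection{Derivatives of the curvature}
The next lemma adds an interpolation step to the method of \cite[Section 5]{BMW}. Recall that on a fixed ball, for $0\le m\le N$,
\begin{equation}\label{e.interp}
\|h\|_{C^m}\le C_N\|h\|_{C^0}^{1-m/N}\|h\|_{C^N}^{m/N}.
\end{equation}

\begin{lemma}\label{l.higher}
For every $\lambda'>1$ and $m\ge0$, we have $\|\nabla^mR\|\le C_{m,\lambda'}\,\delta^{-(m+2)\lambda'}$.
\end{lemma}

\begin{proof}
By compactness of the Deligne--Mumford space, it suffices to work near one noded surface, in plumbing coordinates $(t,s)$. There $\ell_{\alpha_i}\asymp|\log|t_i||^{-1}$. By Masur's expansion \cite{Ma1,W1}, the metric is comparable to
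\[
\sum_i\frac{|dt_i|^2}{|t_i|^2\,|\log|t_i||^3}+|ds|^2 .
\]
Fix a point $(t^0,s^0)$, and let $\delta$ denote the value there. Substitute $t_i=t_i^0\exp(z_i\log|t_i^0|)$ in the plumbing directions and $s_j=s_j^0+z_j$ in the others. This defines a holomorphic immersion $\iota$ of a polydisc of fixed radius into $\mathcal T$. The pulled back metric $g$ is comparable to $\sum x_i^2|dz_i|^2$. Here $x_i=|\log|t_i^0||^{-1/2}$ in the plumbing directions and $x_i=1$ otherwise, so that $x_i\ge c\delta$.

McMullen \cite{Mc} constructed covectors $\theta(x,\bar y)\in T_x^*\mathcal T$, holomorphic in $(x,\bar y)\in\mathcal T\times\overline{\mathcal T}$ and uniformly bounded in the Teichm\"uller norm; here the bar denotes the conjugate complex structure. Up to a constant factor, $\theta(x,\bar x)$ is a primitive of the K\"ahler form. See also \cite[Section 1]{BMW}. By Royden's theorem, $\iota$ is non-expanding from the Kobayashi metric to the Teichm\"uller metric. So the pullback of $\theta$ has bounded coefficients on a smaller polydisc. By Cauchy's estimates, each derivative of the coefficients $g_{i\bar j}$ is uniformly bounded on a fixed ball.

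The functions $h_{ij}=g_{i\bar j}/(x_ix_j)$ are thus bounded, and their $C^N$ norms are $O_N(\delta^{-2})$. By \eqref{e.interp} with $N$ large, each of their derivatives is $O(\delta^{1-\lambda'})$. In the coordinates $x_iz_i/\delta^{\lambda'}$, the metric $\delta^{-2\lambda'}g$ has coefficients $h_{ij}$. These are uniformly positive definite, and their derivatives in the new coordinates are bounded. So each covariant derivative of the curvature of $\delta^{-2\lambda'}g$ is bounded. Scaling back proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.moduli}]
Only the third bound in \eqref{e.curv} remains. Fix unit vectors $e,v,y$ at a point, and let $\delta$ denote the value there. Transport $e$ and $v$ in parallel along the geodesic in the direction $y$. For $|u|\le c$, with $c$ small and fixed, let $k(u)$ be the value of $-\langle R(e,v)v,e\rangle$ at time $\delta^\lambda u$.

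On this segment each short $\delta_\alpha$ changes by a bounded factor, and $\omega_\alpha(e,v)$ changes by $O(\delta)$. So \eqref{e.W2} gives
\[
0\le k(u)\le D:=C\,(k(0)+1).
\]
By Lemma \ref{l.higher} with $\lambda'=7/6$, we have $|k^{(m)}|\le C_m\delta^{m\lambda-(m+2)\lambda'}$, which is bounded for $m=14$. Interpolating between these two bounds gives $|k''|\le CD$. Since $k\ge0$, Taylor's formula gives
\[
|k'(0)|\,u\le k(0)+CDu^2\qquad(0<u\le c).
\]
If $k(0)=0$, then $k'(0)=0$. Otherwise take $u=c\sqrt{k(0)/D}$. In both cases
\[
|k'(0)|\le C\sqrt{k(0)D}\le C\big(k(0)+\sqrt{k(0)}\big).
\]
As $k'(0)=-\delta^\lambda\langle(\nabla_yR)(e,v)v,e\rangle$, this is the required bound. The arguments of Sections \ref{s.ibp}--\ref{s.exc} now apply to $M$, and the theorem follows.
\end{proof}

\begin{thebibliography}{BMMW2}

\bibitem[BMMW1]{BMMW1} K. Burns, H. Masur, C. Matheus and A. Wilkinson, \emph{Rates of mixing for the Weil--Petersson geodesic flow I: no rapid mixing in non-exceptional moduli spaces}, Adv. Math. 306 (2017); arXiv:1312.6012.

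\bibitem[BMMW2]{BMMW2} K. Burns, H. Masur, C. Matheus and A. Wilkinson, \emph{Rates of mixing for the Weil--Petersson geodesic flow II: exponential mixing in exceptional moduli spaces}, Geom. Funct. Anal. 27 (2017); arXiv:1605.09037.

\bibitem[BMW]{BMW} K. Burns, H. Masur and A. Wilkinson, \emph{The Weil--Petersson geodesic flow is ergodic}, Ann. of Math. 175 (2012); arXiv:1004.5343.

\bibitem[DFL]{DFL} D. Dolgopyat, B. Fayad and S. Liu, \emph{Multiple Borel--Cantelli lemma in dynamics and MultiLog law for recurrence}, arXiv:2103.08382.

\bibitem[Ea]{Ea} G. K. Eagleson, \emph{Some simple conditions for limit theorems to be mixing}, Teor. Verojatnost. i Primenen. 21 (1976).

\bibitem[GM]{GM} V. Gadre and C. Matheus, \emph{Cusp excursions of random geodesics in Weil--Petersson type metrics}, J. Differential Geom. 121 (2022), 31--55; arXiv:1709.06355.

\bibitem[GN]{GN} S. Galatolo and I. Nisoli, \emph{Shrinking targets in fast mixing flows and the geodesic flow on negatively curved manifolds}, arXiv:1101.0486.

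\bibitem[GW]{GW} M. Gerber and A. Wilkinson, \emph{H\"older regularity of horocycle foliations}, J. Differential Geom. 52 (1999).

\bibitem[HKKP]{HKKP} M. Holland, M. Kirsebom, P. Kunde and T. Persson, \emph{Dichotomy results for eventually always hitting time statistics and almost sure growth of extremes}, arXiv:2109.06314.

\bibitem[JKS]{JKS} J. Jaerisch, M. Kesseb\"ohmer and B. O. Stratmann, \emph{A Fr\'echet law and an Erd\H{o}s--Philipp law for maximal cuspidal windings}, arXiv:1109.3583.

\bibitem[KS]{KS} A. Katok and J.-M. Strelcyn, with F. Ledrappier and F. Przytycki, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. 1222, Springer, 1986.

\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem[Ma1]{Ma1} H. Masur, \emph{The extension of the Weil--Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).

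\bibitem[Ma2]{Ma2} H. Masur, \emph{Logarithmic law for geodesics in moduli space}, Contemp. Math. 150 (1993).

\bibitem[Mc]{Mc} C. McMullen, \emph{The moduli space of Riemann surfaces is K\"ahler hyperbolic}, Ann. of Math. 151 (2000).

\bibitem[Mi]{Mi} M. Mirzakhani, \emph{Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces}, Invent. Math. 167 (2007).

\bibitem[RS]{RS} H. Robbins and D. Siegmund, \emph{On the law of the iterated logarithm for maxima and minima}, Proc. Sixth Berkeley Symp. Math. Statist. Probab., vol. III, 1972.

\bibitem[Ru]{Ru} D. Ruelle, \emph{Differentiation of SRB states}, Comm. Math. Phys. 187 (1997).

\bibitem[Su]{Su} D. Sullivan, \emph{Disjoint spheres, approximation by imaginary quadratic numbers, and the logarithm law for geodesics}, Acta Math. 149 (1982).

\bibitem[W1]{W1} S. Wolpert, \emph{Geometry of the Weil--Petersson completion of Teichm\"uller space}, Surv. Differ. Geom. 8 (2003); arXiv:math/0502528.

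\bibitem[W2]{W2} S. Wolpert, \emph{Extension of the Weil--Petersson connection}, Duke Math. J. 146 (2009); arXiv:0709.2513.

\bibitem[W3]{W3} S. Wolpert, \emph{Geodesic-length functions and the Weil--Petersson curvature tensor}, J. Differential Geom. 91 (2012); arXiv:1008.2293.

\end{thebibliography}

\end{document}
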